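\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Recovering a time-dependent metric]{Recovering a time-dependent metric from the Schr\"odinger propagator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H(t)$ be a magnetic Schr\"odinger operator on a complete manifold $X$, whose metric and potentials all depend on time. Suppose that this dependence is Gevrey of order less than two; in particular it may be compactly supported. We show that, for real potentials, measurements in an arbitrarily small open set determine $X$ and $H(t)$ up to gauge. For compactly supported perturbations of the Laplacian on $\RR^n$, we show that $H(t)$ is likewise determined by the propagator between two fixed times, or by the scattering map. No condition is placed on the geodesic flow.

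As in work of Hassell and Wunsch, we read distances from the quadratic oscillation of the propagator. This turns the Schr\"odinger equation into a wave equation with memory, for which we prove sharp unique continuation. As a result, the short-time behaviour of any solution in an open set determines the distance from that set to the support of the initial data.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected manifold without boundary and let $I\subset\RR$ be an open interval. Suppose that for each $t\in I$ we are given a complete metric $g(t)$, a real one-form $a(t)$ and a bounded complex potential $V(t)$. These are to be smooth on $I\times X$ and independent of $t$ outside a fixed compact subset of $X$. (The last condition is empty when $X$ is closed.) Put
$$
H(t)=(d+ia)^*(d+ia)+V,
$$
the adjoint being taken with respect to $g(t)$. We let $H(t)$ act on half-densities, trivialized by $|dg(t)|^{1/2}$, so that the Hilbert space $L^2(X)$ does not depend on $t$. The equation
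\begin{equation}\label{sch}
(D_t+H(t))u=0,\qquad D_t=-i\pa_t,
\end{equation}
then has a propagator $U(t,t')$, which is unitary if $V$ is real.

We call $H$ \emph{admissible} if there is $\sigma\in(1,2)$ such that each coefficient $c$ of $H$, in local coordinates, satisfies
\begin{equation}\label{gevrey}
|\pa_t^j\pa_x^\alpha c|\le C^{j+1}j!^{\sigma},\qquad j\ge0,\quad|\alpha|\le2,
\end{equation}
on compact sets. This class is not quasi-analytic, so a perturbation may be switched on and off in finite time. In the space variables only smoothness is required.

Our subject is Gel'fand's inverse problem for \eqref{sch}: do observations of its solutions determine $X$ and $H$? Fix a nonempty open set $O\subset X$. For $h\in C_c^\infty(I\times O)$, let
$$
u^h(t)=i\int_{t'<t}U(t,t')h(t')\,dt'
$$
be the forward solution with source $h$. The \emph{source-to-solution map} is $\Lambda h=u^h|_{I\times O}$.

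There is an evident limit to what $\Lambda$ can see. Let $\tilde H$ be a second family, on a manifold $\tilde X$ that also contains $O$. We say that $H$ and $\tilde H$ are \emph{gauge equivalent relative to $O$} if
\begin{equation}\label{gauge}
(D_t+\tilde H)\circ\theta\psi^*=\theta\psi^*\circ(D_t+H)
\end{equation}
for a smooth family of diffeomorphisms $\psi_t:\tilde X\to X$ and a smooth nonvanishing function $\theta$ on $I\times\tilde X$, with $\psi_t=\mathrm{id}$ and $\theta=1$ on $O$. Such a transformation does not alter a solution inside $O$. The principal symbols in \eqref{gauge} give $\tilde g(t)=\psi_t^*g(t)$. Our main result is that nothing else is lost.

\begin{theorem}\label{main}
Let $H$ and $\tilde H$ be admissible, with real potentials. If $\Lambda=\tilde\Lambda$, then $H$ and $\tilde H$ are gauge equivalent relative to $O$, with $|\theta|=1$. In particular $(X,g(t))$ and $(\tilde X,\tilde g(t))$ are isometric for every $t\in I$.
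\end{theorem}

\begin{remark}
The interval $I$ and the set $O$ may be arbitrarily small. Trapping and conjugate points are allowed, and so are regions that no geodesic from $O$ ever enters.
\end{remark}

On Euclidean space it is enough to know the propagator between one pair of times, and the potentials may be complex.

\begin{theorem}\label{final}
Let $H$ and $\tilde H$ be admissible families on $\RR^n$, both equal to the flat Laplacian in $O=\{|x|>R\}$, and let $[0,T]\subset I$. If $U(T,0)=\tilde U(T,0)$, then $H$ and $\tilde H$ are gauge equivalent relative to $O$ on the interval $(0,T)$.
\end{theorem}

\begin{remark}
If the perturbation is supported in $0<t<T$, then $U(T,0)$ and the scattering map of \cite{GGH} differ only by composition with the free flow and the Fourier transform. So the scattering map determines $g(t)$ up to isometry for every $t$. This includes the operator $D_t+\Delta_{g(t)}+V$ acting on functions, since passing to half-densities just adds $\frac i4\pa_t\log\det g$ to $V$.
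\end{remark}

Some motivation comes from the work of Hassell and Wunsch \cite{HW} on nontrapping scattering manifolds. In our normalization, they showed that the propagator oscillates like $e^{is^2/4t}$, where $s$ is the length of a geodesic. When the leading part $e^{ir^2/4t}$ is divided out, with $r$ the radial variable, there remains an oscillation whose frequency is proportional to the sojourn time, the limit of $s-r$. This frequency tells how far along the geodesic a singularity of the data lies. Distances therefore survive in the phase, although the speed of propagation is infinite.

We are concerned with supports instead of singularities, and we make $s$ an independent variable. Suppose that $0\in I$, and try to write a solution of \eqref{sch} for small $t>0$ as
\begin{equation}\label{ansatz}
u(t)\sim(4\pi it)^{-1/2}\int e^{is^2/4t}\,\pa_sv(s)\,ds,
\end{equation}
with $v$ odd in $s$. We call $v$ the \emph{sojourn transform} of $u$. Integrating by parts, one finds that $D_t$ acts on $v$ as $\pa_s^2$, while multiplication by $t$ acts as the Volterra operator
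$$
\cT v(s)=-\frac i2\int_0^s s'v(s')\,ds'.
$$
If $\sum H_jt^j$ is the Taylor series of $H(t)$, then \eqref{sch} becomes
\begin{equation}\label{memory}
\pa_s^2v+\sum_{j\ge0}H_j\cT^jv=0,\qquad v(0)=0,\quad\pa_sv(0)=u(0).
\end{equation}
The Taylor series usually diverges, with $H_j$ of size $j!^{\sigma-1}$. But $\cT^j$ has size $1/j!$, so the series in \eqref{memory} converges because $\sigma<2$. We obtain a wave equation for the frozen metric $g(0)$, with memory terms that account for all the time dependence.

Formula \eqref{ansatz} is only motivation; its rigorous form is Proposition~\ref{compare}. Combined with a unique continuation theorem for \eqref{memory}, it gives the following result, on which the other two rest.

\begin{theorem}\label{support}
Let $H$ be admissible, let $[t_0,t_0+T]\subset I$ with $T>0$, and let $u(t)=U(t,t_0)f$ with $f\in L^2(X)$. Then for every nonempty open $B\subset X$,
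\begin{equation}\label{varadhan}
\limsup_{\mu\to+\infty}\sqrt{\frac2\mu}\,\log\Big\|\int_0^Te^{-\mu t}u(t_0+t)\,dt\Big\|_{L^2(B)}=-\dist_{g(t_0)}(B,\supp f).
\end{equation}
In particular, if $u$ vanishes on $(t_0,t_0+T)\times B$, then $u=0$.
\end{theorem}

\noindent\emph{Example.} Take $H=-\pa_x^2$ on $\RR$. Then \eqref{memory} is the wave equation, $v(s,x)=\frac12\int_{x-s}^{x+s}f$, and \eqref{ansatz} is the usual formula for the free flow. With $\zeta=e^{-i\pi/4}\mu^{1/2}$ we have
$$
i\int_0^\infty e^{-\mu t}u(t,x)\,dt=\frac1{2\zeta}\int e^{-\zeta|x-y|}f(y)\,dy.
$$
Since $\Re\zeta=\sqrt{\mu/2}$, this explains the constant in \eqref{varadhan}.

\medskip

For time-independent coefficients, Gel'fand's problem is solved by the boundary control method of Belishev \cite{Be} and Belishev--Kurylev \cite{BK}, together with Tataru's unique continuation theorem \cite{Ta1}. See \cite{KKL} for an account, \cite{KKLM} for the Schr\"odinger equation, and \cite{HLOS} for measurements in an open subset of a complete manifold. Eskin \cite{Es2} extended the method to wave equations with coefficients analytic in time.

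Results for time-dependent Schr\"odinger operators have relied on the geometry. Time-dependent potentials were recovered by Eskin \cite{Es1} in Euclidean domains and by Kian--Tetlow \cite{KT} on simple manifolds. Caro--Ruiz \cite{CR} recovered them from $U(T,0)$ in flat space. The closest work to ours is that of Jia \cite{J1,J2}, who recovers time-dependent metrics and potentials on $\RR^n$ from the scattering map. The metric is obtained there from lens data, under hypotheses that include a convex foliation.

As far as we know, Theorems~\ref{main} and \ref{final} are the first uniqueness results for \eqref{sch} that allow a time-dependent metric without a geometric hypothesis. The price is \eqref{gevrey}. We do not settle the case of coefficients that are only smooth in time, which \cite{J1,J2} do allow. Our method should not be expected to reach that case, since local unique continuation can then fail \cite{LZ}.

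Unique continuation for \eqref{sch} is known for coefficients analytic in time \cite{Ta1,RZ,Ho,Ta2}. Filippas--Laurent--L\'eautaud \cite{FLL} proved it for a time-independent metric with lower order terms that are Gevrey of order two. The last assertion of Theorem~\ref{support} allows the metric to vary as well, although only for global solutions.

Several tools are borrowed. For time-independent $H$, \eqref{ansatz} is the transmutation of Kannai \cite{Ka}, used for the Schr\"odinger equation by Miller \cite{Mi}. Formula \eqref{varadhan} is an analogue of Varadhan's formula \cite{Va}. We use Tataru's Carleman estimate, and his way of passing from it to a statement about supports. The use of a Gaussian weight in the energy variable is suggested by \cite{FLL}. Recovering a manifold as the spectrum of an algebra of distance functions is an idea from boundary control theory; see \cite{BD}.

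\section{Propagators and Carleman estimates}

\subsection{The propagator}\label{setup}
Let $H$ be admissible. Until the end of Section~\ref{sec:support} we take $t_0=0$ and $[0,T]\subset I$, and distances refer to $g=g(0)$. Unmarked norms are $L^2$ norms.

Put $A=H(0)-V(0)+1$. By completeness $A$ is essentially self-adjoint on $C_c^\infty(X)$, with $A\ge1$, and
$$
\cS(s)=A^{-1/2}\sin(sA^{1/2})
$$
enlarges supports by at most $|s|$; see \cite{Ch}. Let $\cD$ be the domain of $A$, with norm $\|Af\|$, and let $\cD^*$ be its dual, with norm $\|A^{-1}f\|$. By elliptic regularity, $\cD\subset H^2_{\mathrm{loc}}$ and $\cD$ is the domain of every $H(t)$.

Kato's theory \cite{Kato} therefore provides a strongly continuous propagator $U(t,t')$ consisting of bounded invertible operators. For $f\in L^2$, the function $U(t,0)f$ is $C^1$ with values in $\cD^*$ and solves \eqref{sch}. The adjoint family $H(t)^*$ is also admissible, with the same metrics, and its propagator is $(U(t,t')^*)^{-1}$.

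Set $H_j=\pa_t^jH(0)/j!$. For $j\ge1$ these are differential operators of order at most two, supported in a fixed compact set. By \eqref{gevrey} their coefficients are $O(C^jj!^{\sigma-1})$ in $C^2$. Hence, for $j,J\ge1$ and $0\le t\le T$,
\begin{gather}
\|H_j\|_{\cD\to L^2}+\|H_j\|_{L^2\to\cD^*}\le C_0^jj!^{\sigma-1},\label{Hj}\\
\|R_J(t)\|_{L^2\to\cD^*}\le C_0^JJ!^{\sigma-1}t^J,\qquad R_J(t)=H(t)-\sum_{j<J}t^jH_j.\label{RJ}
\end{gather}

\subsection{Two elementary lemmas}
Fix, once and for all, a number $\beta$ with
$$
\max(\tfrac12,\sigma-1)<\beta<1 .
$$
A quantity depending on a large integer $K$ will be called \emph{negligible} if it is $O(K^{-cK})$ for some $c>0$. Multiplying by $C^K$ preserves this property.

\begin{lemma}\label{sums}
Let $C\ge1$. For large $K$,
\begin{equation}\label{head}
\sum_{j=1}^KC^jj!^{\sigma-1}K^{-\beta j}\le2CK^{-\beta},
\end{equation}
and the following sum is negligible:
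\begin{equation}\label{tail}
\sum_{m=0}^K\ \sum_{j>K-m}\frac{C^{m+j}K^{\beta m}j!^{\sigma-1}}{(m+j)!}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{head}, use $j!\le K^{j-1}$ and $CK^{\sigma-1-\beta}\to0$. In \eqref{tail}, put $l=m+j>K$. Then $K^{\beta m}j!^{\sigma-1}\le l^{\beta l}$, so the term is at most $(Cel^{\beta-1})^l\le(CeK^{\beta-1})^l$. Each $l$ occurs $K+1$ times.
\end{proof}

\begin{lemma}\label{PL}
Let $\nu$ be a compactly supported complex measure on $\RR$. If $\int e^{\zeta r}d\nu(r)$ is bounded on some ray from the origin in $\{\Re\zeta>0\}$, then $\nu$ vanishes on $(0,\infty)$.
\end{lemma}

\begin{proof}
The function $F(\zeta)=\int_{r>0}e^{\zeta r}d\nu(r)$ is entire of exponential type. It is bounded on $\{\Re\zeta\le0\}$ and on the ray. The rest of the plane consists of two sectors of opening less than $\pi$, so $F$ is bounded by the Phragm\'en--Lindel\"of principle. Since $F(\zeta)\to0$ as $\zeta\to-\infty$, we get $F=0$.
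\end{proof}

\subsection{A Carleman estimate with a real parameter}
Here we work near the origin in $\RR_s\times\RR^N_x$. Let $P=\pa_s^2+P_0$, where $P_0$ is a second order operator in $x$ with smooth coefficients independent of $s$, whose principal symbol is that of a Riemannian metric $g$. Let $p(Y,\Xi)$ be the principal symbol of $P$, where $Y=(s,x)$. Given a real quadratic polynomial $\varphi$ and $\epsilon,\tau>0$, define
$$
G=\exp(-\epsilon D_s^2/2\tau),\qquad Q=Ge^{\tau\varphi}.
$$
Note that $\|G\|\le1$, and that $Q$ commutes with multiplication by functions of $x$. We quote the following estimate of Tataru \cite{Ta1,Ta2}; see also \cite[Theorem 2.2]{LL}.

\begin{theorem}\label{tataru}
Suppose that
\begin{equation}\label{pseudo}
\tau^{-1}\Im(\overline{p_\Xi}\cdot p_Y)+\varphi''(p_\Xi,\overline{p_\Xi})>0
\end{equation}
at every zero of $p$ of the form $(0,(0,\xi)+i\tau\,d\varphi(0))$ with $\xi\in\RR^N$ and $\tau>0$. Then there are $\epsilon,\delta,C>0$ and a ball $\Omega$ about $0$ such that, for large $\tau$ and all $z\in H^2$ with compact support in $\Omega$,
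$$
\tau^{3/2}\|Qz\|+\tau^{1/2}\|\nabla Qz\|\le C\|QPz\|+Ce^{-\delta\tau}\sum_{|\alpha|\le2}\|e^{\tau\varphi}\pa^\alpha z\|.
$$
\end{theorem}

We need to control second derivatives, and to allow a large real constant to be added to $P$.

\begin{proposition}\label{carleman}
Let $\Phi$ be smooth and real, with $\Phi(0)=0$ and $|\pa_s\Phi|<|d_x\Phi|_g$ at $0$. There are a quadratic polynomial $\varphi$ with $\varphi(0)=0$, constants $\epsilon,\delta,C>0$, and an arbitrarily small ball $\Omega$ about $0$, with the following properties. First, $\varphi<0$ on $(\Omega\cap\{\Phi\le0\})\setminus\{0\}$. Second,
\begin{equation}\label{carl}
\sum_{|\alpha|\le2}\|Q\pa_x^\alpha z\|\le C\tau^{1/2}\|Q(P-E)z\|+Ce^{-\delta\tau}\|z\|_{H^2}
\end{equation}
for large $\tau$, all $E\in[-\tau^2,\tau^2]$, and all $z\in H^2$ with compact support in $\Omega\cap\{\Phi\le0\}$.
\end{proposition}

\begin{proof}
Let $\Phi_1,\Phi_2$ be the Taylor polynomials of $\Phi$ of orders one and two. For a large constant $\nu$, put $\varphi=\Phi_2+\nu\Phi_1^2-|Y|^2$. Then $\varphi=\Phi+\nu\Phi^2-|Y|^2+O(|Y|^3)$, which gives the first property.

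Introduce two more space variables. We claim that Theorem~\ref{tataru} applies to $P-\pa_{y_1}^2-\pa_{y_2}^2$ with the weight $\varphi+y_1$. At a zero of the kind considered there, the equation $\Re p=0$ gives $|\xi|\le C\tau$. So the left side of \eqref{pseudo} is at least $2\nu|d\Phi\cdot p_\Xi|^2-C\tau^2$, with $C$ independent of $\nu$. Moreover
$$
\Im(d\Phi\cdot p_\Xi)=2\tau\big(|d_x\Phi|_g^2-(\pa_s\Phi)^2\big)\neq0.
$$
Hence \eqref{pseudo} holds for large $\nu$.

Apply the theorem to $\chi(y)e^{-\tau y_1+i\omega y_2}z$, where $\chi\ne0$ is a fixed cutoff with small support and $\omega=(\tau^2-E)^{1/2}\le2\tau$. On the exponential, $-\pa_{y_1}^2-\pa_{y_2}^2$ acts as multiplication by $-E$. Terms in which $\chi$ is differentiated contribute $O(\tau)\|Qz\|$ and can be absorbed. Write $\cE$ for any quantity bounded by $Ce^{-\delta\tau}\|z\|_{H^2}$, where $\delta>0$ may decrease from line to line. As $\varphi\le0$ on $\supp z$, we obtain
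\begin{equation}\label{M}
M:=\tau^2\|Qz\|+\tau\|\nabla Qz\|\le C\tau^{1/2}\|Q(P-E)z\|+\cE.
\end{equation}

It remains to estimate second derivatives. Let $Z\in L^2$ be supported in $|s|\le1$. Splitting the frequencies at $|D_s|=\tau$ gives
\begin{equation}\label{Ds}
\|\pa_s^kGZ\|\le\tau^k\|GZ\|+Ce^{-\delta\tau}\|Z\|,\qquad k=1,2.
\end{equation}
The Gaussian kernel of $G$ shows that $sGZ$ has norm $O(e^{-\delta\tau})\|Z\|$ in the region $|s|\ge2$. Since $Gs=(s+\epsilon\tau^{-1}\pa_s)G$, it follows that
\begin{equation}\label{sZ}
\|G(sZ)\|\le C\|GZ\|+Ce^{-\delta\tau}\|Z\|.
\end{equation}
Now take $Z=e^{\tau\varphi}z$. For a derivative $\pa^\alpha$ in $(s,x)$ of order at most two, $e^{\tau\varphi}\pa^\alpha z-\pa^\alpha Z$ is a sum of terms $\tau c\,\pa Z$ and $\tau^kcZ$, with $k\le2$ and $c$ a polynomial. Using \eqref{sZ} repeatedly, we get
\begin{equation}\label{commute}
\|Q\pa^\alpha z-\pa^\alpha Qz\|\le CM+\cE .
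\end{equation}
By \eqref{Ds} and \eqref{commute}, $\|Q\pa_s^2z\|\le CM+\cE$. Also $\|EQz\|\le M$. Therefore
$$
\|P_0Qz\|\le\|Q(P-E)z\|+CM+\cE.
$$
For each $s$, the function $Qz(s,\cdot)$ is supported in a fixed compact set. The elliptic estimate for $P_0$, together with \eqref{commute} and \eqref{M}, now gives \eqref{carl}.
\end{proof}

\section{The sojourn transform}

Fix $f\in L^2(X)$ and let $u(t)=U(t,0)f$. We first solve \eqref{memory}, then rewrite it as a system whose coefficients are independent of $s$, and finally compare its solution with $u$. Primes denote $s$-derivatives. Constants may depend on $f$ and on the length $S$ of the interval considered.

\subsection{Step 1 --- the equation with memory}

\begin{proposition}\label{exist}
Equation \eqref{memory}, with $v'(0)=f$, has an odd solution $v\in C^1(\RR;L^2)\cap C^2(\RR;\cD^*)$ with $\cT v\in C(\RR;\cD)$. It satisfies
\begin{equation}\label{cone}
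\supp v\subset\{(s,x):\dist(x,\supp f)\le|s|\}.
\end{equation}
\end{proposition}

\begin{proof}
We seek $v$ on $[0,S]$ in the form
$$
v(s)=\cS(s)f+\int_0^s\cS(s-s')F(s')\,ds',\qquad F\in C([0,S];L^2).
$$
Then $v''+Av=F$, $v(0)=0$ and $v'(0)=f$. Both $\|v(s)\|$ and $\|v'(s)\|$ are at most $n(s)=\|f\|+\int_0^s\|F\|$.

The operator $\cT$ gains the derivative that is needed. Indeed, substituting $Av=F-v''$ and integrating by parts,
$$
A\cT v(s)=-\frac i2\Big(\int_0^ss'F(s')\,ds'-sv'(s)+v(s)\Big).
$$
So $\cT v$ is continuous in $\cD$, and $\|\cT v(s)\|_\cD\le Cn(s)$. In any Banach space, induction gives
\begin{equation}\label{Tj}
\|\cT^jw(s)\|\le\frac{(s^2/4)^j}{j!}\sup_{[0,s]}\|w\|.
\end{equation}
By \eqref{Hj}, and because $\sigma<2$,
$$
\sum_{j\ge1}\|H_j\cT^jv(s)\|\le Cn(s)\sum_{j\ge1}\frac{C_0^jj!^{\sigma-1}(S^2/4)^{j-1}}{(j-1)!}\le Cn(s).
$$
Equation \eqref{memory} is equivalent to
$$
F=(1-V(0))v-\sum_{j\ge1}H_j\cT^jv .
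$$
The right side is an affine function of $F$, and its linear part is bounded at $s$ by $C\int_0^s\|F\|$. So there is a unique solution, obtained by iteration.

The operators $\cT$ and $H_j$, multiplication by $V(0)$, and convolution with $\cS$ all preserve the condition \eqref{cone}. Hence that condition holds for each iterate and for the limit. Finally $S$ is arbitrary, $F(0)=0$, and $\cT$ preserves oddness, so the odd extension solves \eqref{memory} on $\RR$.
\end{proof}

\subsection{Step 2 --- removing the memory}
Put $v_m=\cT^mv$; under \eqref{ansatz} this corresponds to $t^mu$. By \eqref{Tj} and the identity $v_m'=-\frac i2sv_{m-1}$, we have on $|s|\le S$
\begin{equation}\label{vm}
\|v_m\|+\|v_m'\|\le\frac{C^{m+1}}{m!}\quad(m\ge0),\qquad\|v_m\|_\cD\le\frac{C^{m+1}}{m!}\quad(m\ge1).
\end{equation}
Also $v_m(0)=0$ and $v_m'(0)=\delta_{m0}f$.

If $w(0)=0$, then $(\cT w)''=\cT w''-iw$. Induction gives $v_m''=\cT^mv''-imv_{m-1}$. Applying $\cT^m$ to \eqref{memory}, we therefore obtain
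\begin{equation}\label{system}
v_m''+\sum_{j\ge0}H_jv_{m+j}+imv_{m-1}=0,\qquad m\ge0.
\end{equation}
This system is local, and its coefficients do not depend on $s$.

\subsection{Step 3 --- comparison with the propagator}

\begin{proposition}\label{compare}
Let $S>0$ and $\zeta=e^{-i\pi/4}\mu^{1/2}$. As $\mu\to+\infty$,
$$
\Big\|i\int_0^Te^{-\mu t}u(t)\,dt-\int_0^Se^{-\zeta s}v(s)\,ds\Big\|\le\exp\big(-S\Re\zeta+o(\mu^{1/2})\big).
$$
\end{proposition}

\begin{proof}
Let $K=\lfloor\mu^{1/2}\rfloor$ and $\kappa=K^\beta$. For $m\geq0$ put
$$
\hat u_m=i\int_0^Te^{-\mu t}t^mu(t)\,dt,\qquad\hat v_m=\int_0^Se^{-\zeta s}v_m(s)\,ds.
$$
Integrate \eqref{sch} against $e^{-\mu t}t^m$ and \eqref{system} against $e^{-\zeta s}$, noting that $\zeta^2=-i\mu$. For $0\le m\le K$ we obtain, in $\cD^*$,
\begin{align*}
(H_0-i\mu)\hat u_m+\sum_{j=1}^{K-m}H_j\hat u_{m+j}+im\hat u_{m-1}&=\delta_{m0}f+q_m,\\
(H_0-i\mu)\hat v_m+\sum_{j=1}^{K-m}H_j\hat v_{m+j}+im\hat v_{m-1}&=\delta_{m0}f+r_m,
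\end{align*}
where
\begin{align*}
q_m&=-e^{-\mu T}T^mu(T)-i\int_0^Te^{-\mu t}t^mR_{K-m+1}(t)u(t)\,dt,\\
r_m&=-e^{-\zeta S}\big(v_m'(S)+\zeta v_m(S)\big)-\sum_{j>K-m}H_j\hat v_{m+j}.
\end{align*}

We estimate the contribution of each of these four terms to
$$
\rho=\sum_{m\le K}\kappa^m\big(\|q_m\|_{\cD^*}+\|r_m\|_{\cD^*}\big).
$$
The first contributes $O(e^{-\mu T/2})$, since $K\log K=o(\mu)$. For the second, use \eqref{RJ} and the inequality $C_0(K+1)^{\sigma-1}\le\kappa$. Its contribution is at most
$$
C(K+1)\kappa^{K+1}(K+1)!\,\mu^{-K-2}\le C(2K^{\beta-1})^{K+1},
$$
which is negligible. By \eqref{vm}, the third contributes at most $C\mu^{1/2}e^{C\kappa}e^{-S\Re\zeta}$. The fourth is negligible by \eqref{Hj}, \eqref{vm} and \eqref{tail}. Since $\kappa=o(\mu^{1/2})$, we conclude that $\rho\le\exp(-S\Re\zeta+o(\mu^{1/2}))$.

Now $H_0-A$ is bounded on $L^2$. So for large $\mu$ the inverse of $H_0-i\mu$ has norm at most $2/\mu$ on $L^2$, and norm at most $C$ from $\cD^*$ to $L^2$. Subtract the two systems, apply this inverse, and set $N=\sum_{m\le K}\kappa^m\|\hat u_m-\hat v_m\|$. This gives
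$$
N\le\Big(C\sum_{j=1}^KC_0^jj!^{\sigma-1}\kappa^{-j}+\frac{2K\kappa}\mu\Big)N+C\rho .
$$
The bracket tends to zero by \eqref{head}. Hence $\|\hat u_0-\hat v_0\|\le N\le C\rho$.
\end{proof}

\section{Unique continuation}

In this section $(w_m)_{m\ge0}$ is a solution of \eqref{system} on $\RR\times X$ such that
\begin{equation}\label{wm}
\|w_m\|_{H^2(\Omega)}\le C_\Omega^{m+1}/m!
\end{equation}
for every relatively compact open set $\Omega$. Let $\Sigma$ be the closure of the union of the supports of the $w_m$.

\subsection{Timelike hypersurfaces}

\begin{proposition}\label{local}
Let $\Phi$ be smooth and real near $Y_0\in\RR\times X$, with $\Phi(Y_0)=0$ and $|\pa_s\Phi|<|d_x\Phi|_g$ at $Y_0$. If $\Sigma\subset\{\Phi\le0\}$ near $Y_0$, then $Y_0\notin\Sigma$.
\end{proposition}

\begin{proof}
Take coordinates centred at $Y_0$, and let $P=\pa_s^2+H_0$. Let $\varphi$, $Q$ and $\Omega$ be given by Proposition~\ref{carleman}, with $\Omega$ so small that $\Sigma\cap\Omega\subset\{\Phi\le0\}$. Choose $\chi\in C_c^\infty(\Omega)$ equal to one near $0$. Then $\varphi\le0$ on $\Sigma\cap\Omega$, and $\varphi\le-\delta_1<0$ on $\Sigma\cap\supp d\chi$.

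The term $imw_{m-1}$ in \eqref{system} is too large to be treated as an error. We turn it into multiplication by a real variable $E$, using a generating function. Let $K=\lfloor\tau\rfloor$ and
$$
\cW(E)=\sum_{m=0}^K\frac{(iE)^m}{m!}w_m,\qquad\cZ(E)=\chi\cW(E).
$$
Multiply \eqref{system} by $(iE)^m/m!$ and sum over $m\le K$. With $D_E=-i\pa_E$, this gives
\begin{equation}\label{gen}
(P-E)\cZ+\sum_{j=1}^KH_jD_E^j\cZ=F_1+F_2,
\end{equation}
where
\begin{align*}
F_1&=[P,\chi]\cW+\sum_{j=1}^K[H_j,\chi]D_E^j\cW,\\
F_2&=-\chi E\frac{(iE)^K}{K!}w_K-\chi\sum_{m=0}^K\frac{(iE)^m}{m!}\sum_{j>K-m}H_jw_{m+j}.
\end{align*}
From \eqref{wm} and $(m+j)!\ge m!\,j!$ we get
\begin{equation}\label{growth}
\|D_E^j\cW(E)\|_{H^2(\Omega)}\le\frac{C^{j+1}}{j!}e^{C|E|^{1/2}},\qquad j\ge0.
\end{equation}
As $F_1$ is supported where $\varphi\le-\delta_1$, and $\sigma<2$, it follows that
\begin{equation}\label{F1}
\|QF_1(E)\|\le Ce^{-\delta_1\tau}e^{C|E|^{1/2}}.
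\end{equation}

Let $\gamma$ be the centred Gaussian probability measure in $E$ with standard deviation $L=K^{\beta+1/2}$, and write $\|\cdot\|_\gamma$ for the $L^2(\gamma)$ norm. The orthonormal Hermite polynomials $h_k$ for $\gamma$ satisfy $\pa_Eh_k=L^{-1}\sqrt k\,h_{k-1}$ and $|h_k(0)|\le1$. So a polynomial $q$ of degree at most $K$, with values in any Hilbert space, obeys
\begin{equation}\label{bernstein}
\|D_Eq\|_\gamma\le K^{-\beta}\|q\|_\gamma,\qquad\|q(0)\|\le(K+1)^{1/2}\|q\|_\gamma .
\end{equation}
The Gaussian moments give
$$
\|E^m/m!\|_\gamma\le(2L)^m/\sqrt{m!}\le e^{K/2}(2K^\beta)^m.
$$
With \eqref{wm} and \eqref{tail}, this shows that $\|QF_2\|_\gamma$ is negligible.

Next, Young's inequality gives $C|E|^{1/2}\le E^2/8L^2+C'L^{2/3}$. Because $\beta<1$, we have $L^{2/3}=o(\tau)$ and $\tau=o(\tau^4/L^2)$. Hence, for large $\tau$,
\begin{equation}\label{gauss}
\|e^{C|E|^{1/2}}\|_\gamma\le e^{o(\tau)},\qquad\|1_{|E|>\tau^2}\,e^{C|E|^{1/2}}\|_\gamma\le e^{-\tau}.
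\end{equation}

Now define
$$
N^2=\sum_{|\alpha|\le2}\int\|Q\pa_x^\alpha\cZ(E)\|^2\,d\gamma(E).
$$
Each $Q\pa_x^\alpha\cZ$ is a polynomial in $E$ of degree at most $K$, and $Q$ commutes with the coefficients of $H_j$. By \eqref{bernstein} and \eqref{head},
$$
\sum_{j=1}^K\|QH_jD_E^j\cZ\|_\gamma\le\sum_{j=1}^KC^jj!^{\sigma-1}K^{-\beta j}N\le CK^{-\beta}N.
$$
For $|E|\le\tau^2$ we apply \eqref{carl} to $\cZ(E)$ and substitute \eqref{gen}. For $|E|>\tau^2$ we use \eqref{growth} with $j=0$. Taking account of \eqref{F1} and \eqref{gauss}, we obtain
$$
N\le C\tau^{1/2}K^{-\beta}N+e^{-2\delta_2\tau}
$$
for some $\delta_2>0$ and all large $\tau$. The first term on the right can be absorbed, since $\beta>1/2$. As $\chi w_m=(D_E^m\cZ)(0)$ for $m\le K$, \eqref{bernstein} gives, for every fixed $m$ and large $\tau$,
$$
\|Q(\chi w_m)\|\le e^{-\delta_2\tau}.
$$

Finally, let $b\in L^2$ have compactly supported Fourier transform. Then $G^{-1}b$ stays bounded as $\tau\to\infty$, so
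$$
\int e^{\tau(\varphi+\delta_2)}\chi w_m\bar b\,ds\,dx=O(1).
$$
Apply Lemma~\ref{PL} to the image of the measure $\chi w_m\bar b\,ds\,dx$ under $\varphi+\delta_2$. It shows that the integral of $\chi w_m\bar b$ over $\{\varphi>-\delta_2\}$ is zero. Such $b$ are dense, so $\chi w_m=0$ on that set. Since $\delta_2$ does not depend on $m$, all the $w_m$ vanish in a common neighbourhood of $Y_0$.
\end{proof}

\subsection{The arrival time}
For $x\in X$ define
$$
\ell(x)=\inf\{|s|:(s,x)\in\Sigma\}\in[0,\infty].
$$

\begin{lemma}\label{lip}
For all $x,y\in X$ we have $\ell(y)\le\ell(x)+\dist(x,y)$.
\end{lemma}

\begin{proof}
Let $r$ be smaller than the injectivity radius at $y$. Suppose first that $\dist(x,y)\le r/2$; we may assume that $\ell(x)<\infty$. Given $\eta>0$, choose a smooth function $F$ on $[0,r)$ with $F'>1$, with $F(\rho)=(1+\eta)\rho$ on $[0,r/2]$, and with $F(\rho)\to\infty$ as $\rho\to r$. The function
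$$
\Psi(s,x')=(s^2+\eta^2)^{1/2}+F(\dist(x',y))
$$
attains its minimum over $\Sigma\cap\{\dist(x',y)<r\}$ at some point $Y_0=(s_0,x_0)$.

If $x_0\ne y$, then $\Psi$ is smooth near $Y_0$ and $|\pa_s\Psi|<1<|d_{x'}\Psi|_g$ there. This contradicts Proposition~\ref{local}, applied to $\Phi=\Psi(Y_0)-\Psi$. So $x_0=y$, and
$$
\ell(y)\le\Psi(Y_0)\le\ell(x)+\eta+(1+\eta)\dist(x,y).
$$
Now let $\eta\to0$. For general $x$, divide a minimizing geodesic from $y$ to $x$ into short segments.
\end{proof}

\section{Distance to the support}\label{sec:support}

We can now show that the bound \eqref{cone} on the speed of propagation is attained.

\begin{lemma}\label{sharp}
Let $v$ be as in Proposition~\ref{exist}, and let $B\subset X$ be open. If $v=0$ on $(0,S)\times B$, then $f=0$ on $\{\dist(\cdot,B)<S\}$.
\end{lemma}

\begin{proof}
By oddness and the definition of $\cT$, every $v_m$ vanishes on $(-S,S)\times B$. Let $w_m$ be the convolution of $v_m$ in $s$ with a mollifier supported in $|s|<\eta$.

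The $w_m$ solve \eqref{system}, because its coefficients do not depend on $s$. For $m\ge1$ they satisfy \eqref{wm}, by \eqref{vm} and the inclusion $\cD\subset H^2_{\mathrm{loc}}$. For $m=0$, the equation $Av=F-v''$ shows that $w_0\in C^\infty(\RR;\cD)$.

Thus Lemma~\ref{lip} applies. Since $\ell\ge S-\eta$ on $B$, we have $\ell>0$ on $\{\dist(\cdot,B)<S-\eta\}$. So $w_0'(0)$ vanishes on this set. But $w_0'(0)\to f$ in $L^2$ as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{support}]
We may take $t_0=0$ and $f\ne0$. Put $d=\dist(B,\supp f)$, which is finite. By \eqref{cone}, $v(s)$ vanishes on $B$ for $0\le s<d$. So Proposition~\ref{compare}, with any $S>d$, shows that the left side of \eqref{varadhan} is at most $-d$.

Suppose that it were less than $-d'$ for some $d'>d$, and take $S>d'$. By Proposition~\ref{compare}, for each $b\in L^2(B)$ the function
$$
\int_0^Se^{\zeta(d'-s)}\langle v(s),b\rangle\,ds
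$$
is bounded on the ray $\arg\zeta=-\pi/4$. By Lemma~\ref{PL}, $v=0$ on $(0,d')\times B$. Lemma~\ref{sharp} then gives $d\ge d'$, a contradiction.
\end{proof}

\section{Intertwining operators}

Theorem~\ref{support} implies that an operator which intertwines two evolutions, and is the identity on $O$, must conjugate multiplication operators to multiplication operators. This forces it to be a gauge transformation.

\begin{proposition}\label{rigid}
Let $H$ and $\tilde H$ be admissible, and let $O$ be a nonempty open subset of both $X$ and $\tilde X$. Let $W(t):L^2(X)\to L^2(\tilde X)$, $t\in I$, be bounded invertible operators such that
\begin{gather}
W(t)U(t,t')=\tilde U(t,t')W(t'),\label{inter}\\
W(t)f=f=(W(t)^*)^{-1}f\quad\text{on }O,\quad\text{for all }f\in L^2(X).\label{onO}
\end{gather}
Then $W(t)=\theta(t)\psi_t^*$, where $\theta$ and $\psi$ give a gauge equivalence relative to $O$.
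\end{proposition}

\begin{proof}
\emph{Distance functions.} Fix $t$ and write $W=W(t)$. For $y\in O$, let $r_y$ and $\tilde r_y$ be the distances from $y$ with respect to $g(t)$ and $\tilde g(t)$.

By \eqref{inter} and \eqref{onO}, the solutions with data $f$ and $Wf$ at time $t$ agree on $I\times O$. Apply Theorem~\ref{support} to both, and let $B$ shrink to $y$. This gives
$$
\inf_{\supp f}r_y=\inf_{\supp Wf}\tilde r_y .
$$
Hence $W$ maps $L^2(\{r_y\ge S\})$ onto $L^2(\{\tilde r_y\ge S\})$ for every $S>0$.

The same is true of $(W^*)^{-1}$, which intertwines the propagators of the adjoint families. Taking orthogonal complements, we see that $W$ also maps $L^2(\{r_y<S\})$ onto $L^2(\{\tilde r_y<S\})$. So $W1_{\{r_y<S\}}W^{-1}=1_{\{\tilde r_y<S\}}$. Integrating in $S$, we find
\begin{equation}\label{egorov}
W\phi(r_y)W^{-1}=\phi(\tilde r_y),\qquad\phi\in C_c^1([0,\infty)).
\end{equation}

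\emph{The homeomorphism.} Recall that on a complete manifold, if $\dist(x,\cdot)$ is differentiable at $y$, then
\begin{equation}\label{exp}
x=\exp_y\big(-\tfrac12\nabla_y\dist(x,y)^2\big).
\end{equation}
Indeed, this $1$-Lipschitz function decreases at unit rate along a minimizing geodesic from $y$ to $x$. It is differentiable almost everywhere in $O$, so \eqref{exp} shows that the functions $r_y$, $y\in O$, separate the points of $X$.

By the Stone--Weierstrass theorem, the functions $\phi(r_y)$ generate a dense subalgebra of $C_0(X)$. The same holds on $\tilde X$. So \eqref{egorov} shows that conjugation by $W$ is an algebra isomorphism from $C_0(X)$ onto $C_0(\tilde X)$. Any such isomorphism is composition with a homeomorphism $\psi_t:\tilde X\to X$. Thus
\begin{equation}\label{homeo}
WcW^{-1}=c\circ\psi_t\quad(c\in C_0(X)),\qquad r_y\circ\psi_t=\tilde r_y\quad(y\in O).
\end{equation}
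Evaluating the second identity at $y$ gives $\psi_t(y)=y$.

\emph{Smoothness and isometry.} Given $(t_0,x_0)\in I\times\tilde X$, choose $y_0\in O\setminus\{x_0\}$ outside the $\tilde g(t_0)$-cut locus of $x_0$. The minimizing geodesic from $x_0$ to $y_0$ is then unique and nondegenerate, so $\tilde r_y(x)$ is a smooth function of $(t,x,y)$ near $(t_0,x_0,y_0)$. By \eqref{exp} and \eqref{homeo},
$$
\psi_t(x)=\exp_{y_0}\big(-\tfrac12\nabla_y\tilde r_y(x)^2|_{y=y_0}\big),
$$
where $\exp$ and $\nabla$ are those of $g(t)$. Hence $\psi_t(x)$ is smooth in $(t,x)$. By symmetry, so is $\psi_t^{-1}(x)$.

For $t=t_0$ and $y$ near $y_0$, the covectors $d\tilde r_y(x_0)$ fill an open subset of the unit cosphere of $\tilde g(t_0)$. By \eqref{homeo} they also have length one for $\psi_{t_0}^*g(t_0)$. Two quadratic forms that agree on an open cone are equal, so $\tilde g(t_0)=\psi_{t_0}^*g(t_0)$ at $x_0$.

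\emph{The multiplier.} Pullback of half-densities by $\psi_t$ is unitary. By \eqref{homeo}, the invertible operator $W(t)(\psi_t^*)^{-1}$ commutes with $C_0(\tilde X)$. It is therefore multiplication by a function $\theta(t)$ with $\theta(t)^{\pm1}\in L^\infty$. Since \eqref{inter} makes $W(t)^{\pm1}$ strongly continuous, we have $\theta^{\pm1}\in L^\infty_{\mathrm{loc}}(I\times\tilde X)$. By \eqref{onO}, $\theta=1$ on $O$.

Write $\psi^*(D_t+H)(\psi^*)^{-1}=D_t+H'$. Here $H'$ is a smooth family of differential operators on $\tilde X$ with the same principal symbol as $\tilde H$. By \eqref{inter} and Duhamel's formula,
\begin{equation}\label{conj}
(D_t+\tilde H)(\theta\phi)=\theta(D_t+H')\phi,\qquad\phi\in C_c^\infty(I\times\tilde X),
\end{equation}
in the sense of distributions.

In local coordinates, let $\tilde b^k\pa_k$ and $b^k\pa_k$ be the first order parts of $\tilde H$ and $H'$. Take $\phi$ locally equal to $1$, and then to $x^k$. This gives
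\begin{equation}\label{theta}
(D_t+\tilde H)\theta=\theta\,H'1,\qquad2\tilde g^{kl}\pa_l\theta=(\tilde b^k-b^k)\theta .
\end{equation}
By the second equation, every spatial derivative of $\theta$ is a smooth multiple of $\theta$. By the first, so is $\pa_t\theta$. Hence $\theta$ is smooth. It does not vanish, and \eqref{conj} is exactly \eqref{gauge}.
\end{proof}

\section{Recovery of the Hamiltonian}

It remains to construct the intertwining operators from the data.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $t\in I$. We claim that the states $u^h(t)$, with $h\in C_c^\infty(I\times O)$ supported in times less than $t$, are dense in $L^2(X)$. If $f$ is orthogonal to all of them, then by unitarity $U(t',t)f$ vanishes on $O$ for all $t'<t$. So $f=0$, by the last assertion of Theorem~\ref{support}. The same holds on $\tilde X$.

Since $H(t)$ is self-adjoint,
$$
\|u^h(t)\|^2=2\Re\int_{t'<t}\langle ih(t'),(\Lambda h)(t')\rangle\,dt' .
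$$
As $\Lambda=\tilde\Lambda$, the map $u^h(t)\mapsto\tilde u^h(t)$ is well defined and isometric. It therefore extends to a unitary operator $W(t):L^2(X)\to L^2(\tilde X)$.

For $t'<t$, the identity \eqref{inter} holds on the states $u^h(t')$ with $h$ supported in times less than $t'$. By density it holds on all of $L^2(X)$, and the case $t'>t$ follows by inversion. Likewise, \eqref{onO} follows by density from $\Lambda=\tilde\Lambda$ and $(W^*)^{-1}=W$. Proposition~\ref{rigid} now applies, and $|\theta|=1$ because $W(t)$ is unitary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{final}]
Let $W(t)=\tilde U(t,0)U(0,t)$; this satisfies \eqref{inter}. For $f\in L^2(\RR^n)$, put
$$
w(t)=\tilde U(t,0)f-U(t,0)f.
$$
Then $w$ solves the free equation in $O$, and it vanishes at $t=0$ and at $t=T$. Hence
$$
\hat w(E)=\int_0^Te^{iEt}w(t)\,dt
$$
is an $L^2$ solution of $(\Delta-E)\hat w=0$ in $\{|x|>R\}$, where $\Delta$ is the positive flat Laplacian.

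By Rellich's theorem \cite{Re}, such a solution vanishes in $\{|x|>R\}$ when $E>0$. Since $\hat w$ is entire in $E$, we conclude that $w=0$ on $[0,T]\times O$. As $U(t,0)$ is onto, this says that $W(t)f=f$ on $O$ for every $f$.

The adjoint families also have the same propagator from $0$ to $T$. Applying the argument to them gives $(W(t)^*)^{-1}f=f$ on $O$. So \eqref{onO} holds, and Proposition~\ref{rigid} applies on $(0,T)$.
\end{proof}

\begin{remark}
Suppose, in either theorem, that the manifolds, metrics and one-forms are known to coincide. Then $\psi_t$ is an isometry fixing an open set, so it is the identity. The second equation in \eqref{theta} then gives $\theta=1$, whence $V=\tilde V$. Thus a real admissible potential $V(t,x)$ is determined by $\Lambda$ on every closed connected Riemannian manifold, whether or not its geodesic X-ray transform is injective.
\end{remark}

\end{document}
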